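\documentclass[reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Bulk universality for roots of randomized derivatives of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P(z)=(z-x_1)\cdots(z-x_n)$ have real roots, and let
$$Q(z)=\sum_{j=1}^n\gamma_j\prod_{l\neq j}(z-x_l)$$
be its \emph{randomized derivative}, where the $\gamma_j$ are i.i.d.\ Gamma variables of parameter $\beta/2$. For every $\beta>0$, we prove that the roots of the $k$-th randomized derivative near any fixed point of the bulk converge to the $\mathrm{Sine}_\beta$ process as $k\to\infty$. The rate is polynomial in $k$, uniformly in $P$ and in its degree, and consecutive derivatives converge jointly to the $\beta$-bead process. This is bulk universality for the $\beta$-corners process with an arbitrary top row. For i.i.d.\ roots and $k=o(n)$, the condition $k\to\infty$ is necessary and sufficient. For any non-constant positive weights with all moments finite, we show that a universal local limit still exists. We obtain the same limits for the variant of the randomized derivative on the unit circle.
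\end{abstract}

\maketitle

\section{Introduction}
Let $P$ be a polynomial with roots $x_1,\dots,x_n$. Following Galligo, Najnudel and Vu \cite{GNV}, we call
$$Q(z)=\sum_{j=1}^n\gamma_j\prod_{l\neq j}(z-x_l)$$
a \emph{randomized derivative} of $P$ when the weights $\gamma_j$ are positive and i.i.d. Repeating this operation $k$ times with fresh weights gives the $k$-th randomized derivative. The main example is the Gamma distribution of parameter $\beta/2$, and the usual derivative corresponds to $\beta=\infty$. We study the roots of high randomized derivatives at the scale of their spacing, when the roots of $P$ lie on the real line or on the unit circle.

\subsection{Previous work}
The macroscopic distribution of the roots has been studied extensively. For i.i.d.\ complex roots, Kabluchko \cite{Kab} showed that one derivative preserves the limiting measure. The same was proved for $o(n/\log n)$ randomized derivatives in \cite{GNV}, and for $o(n)$ usual derivatives by Zhu \cite{Zhu}, after work of Angst, Nguyen and Poly \cite{ANP}. O'Rourke \cite{OR} treated $k\sim tn$ derivatives for rotationally invariant laws. For real roots and $k\sim tn$, the limit is a rescaled free convolution power \cite{Ste,HK,AGP}, and Galligo and Najnudel \cite{GN} proved that it does not depend on $\beta$. At the microscopic scale, usual differentiation tends to make the roots equally spaced \cite{FR,PS}.

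For real roots and Gamma weights, the successive randomized derivatives form the \emph{$\beta$-corners process} whose top row is the set of roots of $P$. For $\beta=2$ this process is determinantal, and Metcalfe \cite{Met} obtained the sine kernel in the bulk. For general $\beta$, Najnudel and Vir\'ag \cite{NV1} found the bulk limit when the top row is a Gaussian $\beta$ ensemble. This limit is the $\beta$-bead process, which extends the process of Boutillier \cite{Bou}. Huang \cite{Hua} showed that it also describes minors of Wigner matrices. For other top rows, corners of fixed size were treated by Cuenca \cite{Cue}, and edge universality is the subject of recent work of Huang, Xu and Xu \cite{HXX}. We know of no earlier bulk universality theorem for a general top row when $\beta\neq2$, nor for weights which are not Gamma.

\subsection{Our project}
We show that randomized differentiation brings the roots to a local equilibrium which forgets the polynomial. This happens as soon as $k\to\infty$, however slowly compared with $n$. The only assumption is that the Cauchy integral for $P^{(k)}(E)$ has a non-degenerate saddle point away from the real axis. No averaging over the point $E$ is needed. The proof has four steps.
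\begin{itemize}
\item A local law shows that, shortly before time $k$, the roots near $E$ are within $k^{\varepsilon}$ spacings of an arithmetic progression.
\item The distant roots can then be deleted.
\item We differentiate the remaining polynomial and the arithmetic progression with the same weights. The two sets of roots become translates of each other, up to a small fraction of a spacing.
\item The translation is asymptotically uniform modulo the spacing.
\end{itemize}
This plan is borrowed from work on Dyson Brownian motion. Local laws were proved along characteristics by Huang and Landon \cite{HL}. The coupling, and the use of a shift with logarithmic variance, come from Bourgade, Erd\H{o}s, Yau and Yin \cite{BEYY}. The interpolation between initial conditions comes from Landon, Sosoe and Yau \cite{LSY}, and the observable $\sum_ju_j/(x_j-z)$ from Bourgade \cite{Bgd}.

The main new ingredient is a one-step dissipation inequality, \eqref{eq:diss} below, whose constant is computed from a Stieltjes transform at a mesoscopic distance from the real axis. It requires no level repulsion and no invariant measure, and this is why all $\beta>0$ and general weights can be treated. In particular, we do not use the characterization of $\mathrm{Sine}_\beta$ by loop equations, obtained for rational $\beta$ by Bourgade and Huang \cite{BH}.

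\subsection{Organisation of the paper}
Section \ref{sec:rmt} collects the facts from random matrix theory that we use, and Section \ref{sec:res} states the results. The proofs are in Section \ref{sec:line} for the real line and in Section \ref{sec:circle} for the circle. Section \ref{sec:concl} lists some open questions.

\section{Relation with random matrix theory}\label{sec:rmt}
\subsection{Eigenvalues of minors}
Let $D$ be a real diagonal matrix with characteristic polynomial $P$, and let $U$ be Haar distributed on $O(n)$ or $U(n)$. The eigenvalues of the top-left minors of $U^*DU$ of sizes $n-1,n-2,\dots$ have the joint law of the roots of the successive randomized derivatives of $P$, with $\beta=1$ or $\beta=2$ respectively \cite[Proposition 1]{GN}. For general $\beta$ this Markov chain is the $\beta$-corners process, also called the orbital beta process \cite{GM,AN}.

\subsection{The Gaussian $\beta$ ensemble}
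The G$\beta$E of size $N$ has density proportional to $\prod_{i<j}|x_i-x_j|^\beta e^{-\beta\sum x_j^2/4}$. We normalize $\mathrm{Sine}_\beta$ to have intensity one. The following facts are not needed for Theorem \ref{thm:main}.
\begin{itemize}
\item[(G1)] With Gamma weights of parameter $\beta/2$, the randomized derivative maps the G$\beta$E of size $N$ to the G$\beta$E of size $N-1$. The resulting array is the Hermite $\beta$ corners process \cite[Chapter 4]{For}, \cite{GS,AN}.
\item[(G2)] If $E_N/\sqrt N$ converges to a point of $(-2,2)$, then the points $\frac1{2\pi}\sqrt{4N-E_N^2}\,(x_j-E_N)$ converge in law to $\mathrm{Sine}_\beta$ \cite{VV}. The joint limit of consecutive rows is the $\beta$-bead process \cite{NV1}.
\item[(G3)] The number of G$\beta$E points in a half-line differs from $N$ times its mass under the semicircle law on $[-2\sqrt N,2\sqrt N]$ by $O(\sqrt{\log N})$ in $L^2$, uniformly in the half-line. The number of points of $\mathrm{Sine}_\beta$ in $[0,R]$ differs from $R$ by $O(\sqrt{\log(2+R)})$ in $L^2$ \cite{NV2}.
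\end{itemize}

\section{Statements of our results}\label{sec:res}
Throughout the paper, the weights have a fixed law such that
$$\gamma>0,\qquad \E\gamma=1,\qquad \sigma^2:=\operatorname{Var}\gamma>0,\qquad \E\gamma^\kappa<\infty\quad\text{for all }\kappa\geq1.$$
Multiplying the weights by a constant does not move the roots, so Gamma weights are included, with $\sigma^2=2/\beta$.

Let $P$ have $n>k$ real roots. Let $P_s$ be its $s$-th randomized derivative, normalized to be monic, with roots $x_j(s)$. For $z$ in the upper half-plane $\HH$, put
$$m_s(z)=-\frac{P_s'(z)}{P_s(z)}=\sum_j\frac1{x_j(s)-z}.$$
Given $c>0$, we say that $E\in\R$ is a \emph{$c$-bulk point} for $(P,k)$ if there is $w\in\HH$ with
\begin{equation}\label{eq:bulk}
m_0(w)=\frac{k}{E-w},\qquad \Im w\geq c\,|w-E|,\qquad \left|1-\frac{k\,m_0'(w)}{m_0(w)^2}\right|\geq c.
\end{equation}
Thus $w$ is a non-degenerate critical point of $P(z)/(z-E)^k$. The \emph{density} $\rho>0$ and the \emph{tilt} $h\in\R$ are then defined by
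$$m_0(w)=\rho\,(h+i\pi).$$
We record the last derivatives near $E$ in a point process on $\mathbb{Z}_{\geq0}\times\R$:
\begin{equation}\label{eq:Xi}
\Xi=\sum_{q=0}^k\sum_j\delta_{(q,\ \rho(x_j(k-q)-E))}.
\end{equation}
A \emph{test function} is a nonnegative, compactly supported function $f(q,x)$ which is $C^1$ in $x$. We write $\Xi(f)=\int f\,d\Xi$. Convergence in law refers to the vague topology.

\begin{theorem}\label{thm:main}
There exist $a>0$ and point processes $(\Pi_h)_{h\in\R}$, depending only on the law of the weights, with the following property. For every $c>0$ and every test function $f$ there is a constant $C$ such that
$$\left|\E e^{-\Xi(f)}-\E e^{-\Pi_h(f)}\right|\leq Ck^{-a}$$
for all $n>k\geq1$, all polynomials $P$ of degree $n$ with real roots, and all $c$-bulk points $E$. The law of $\Pi_h$ is invariant under translations of $\R$ and continuous in $h$.
\end{theorem}

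\begin{theorem}\label{thm:sine}
For Gamma weights of parameter $\beta/2$, with any $\beta>0$, every row of $\Pi_h$ is a $\mathrm{Sine}_\beta$ process. The whole process $\Pi_h$ is the $\beta$-bead process, namely the limit of the Hermite $\beta$ corners process at $E_N=-2h\sqrt{N/(h^2+\pi^2)}$.
\end{theorem}

We apply these results in two regimes. For a probability measure $\mu$ on $\R$, let $G(z)=\int(x-z)^{-1}d\mu(x)$.

\begin{theorem}\label{thm:macro}
Suppose that the empirical measures of the roots of a sequence of real-rooted polynomials of degree $n$ converge to a probability measure $\mu$, and that $k/n\to t\in(0,1)$. Let $E\in\R$ be of the form $w+t/G(w)$ with $w\in\HH$, and define $\rho,h$ by $nG(w)=\rho(h+i\pi)$. Then $\Xi$ converges in law to $\Pi_h$.
\end{theorem}

Nothing is assumed about the regularity or the tails of $\mu$, or about the speed of convergence to $\mu$. By the subordination theory of free convolution powers \cite{BB1,BB2}, these points $E$ carry all the mass of the limiting root distribution except for its atoms. For $\beta=1$, the theorem gives GOE statistics at a fixed energy for the minors of a randomly rotated real symmetric matrix.

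The second regime is $k=o(n)$, where the macroscopic distribution does not move.

\begin{theorem}\label{thm:iid}
Let the roots of $P$ be i.i.d.\ with law $\mu$, independent of the weights. Suppose that $G$ has a finite nontangential limit $G(E)\in\HH$ at $E$; this holds at almost every point for the absolutely continuous part of $\mu$. Define $\rho,h$ by $nG(E)=\rho(h+i\pi)$, and let $k=o(n)$. If $k\to\infty$, then $\Xi$ converges in law to $\Pi_h$. For Gamma weights, the row $q=0$ of $\Xi$ converges to $\mathrm{Sine}_\beta$ if and only if $k\to\infty$.
\end{theorem}

Now let $P$ have roots $e^{ix_1},\dots,e^{ix_n}$ on the unit circle. The circular variant of the randomized derivative \cite{GNV} is
$$P(z)\sum_{j=1}^n\gamma_j\,\frac{e^{ix_j}+z}{e^{ix_j}-z}.$$
It has $n$ roots on the circle, so it can be iterated indefinitely. For $\beta=2$ it describes the multiplication of a unitary matrix by a random reflection \cite{NV1}. We define bulk points and $\Xi$ by \eqref{eq:bulk} and \eqref{eq:Xi}, using all determinations of the arguments of the roots and
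$$m_0(z)=\frac12\sum_{j=1}^n\cot\frac{x_j-z}2 .$$
We add the condition $\Im w\leq1/c$ to \eqref{eq:bulk}.

\begin{theorem}\label{thm:circle}
The estimate of Theorem \ref{thm:main} holds for the circular variant, for all $n,k\geq1$ and with the same processes $\Pi_h$. Moreover:
\begin{itemize}
\item[(i)] If $k/n$ stays in a compact subset of $(1,\infty)$, there is $c>0$ such that every $E$ is a $c$-bulk point for every $P$.
\item[(ii)] If $n\to\infty$ and $k/n\to\infty$, then for arbitrary $P$ and $E$ the process $\Xi$ with $\rho=n/2\pi$ converges in law to $\Pi_0$.
\item[(iii)] For i.i.d.\ roots, $k\to\infty$ and $k=o(n)$, the convergence in Theorem \ref{thm:iid} holds with $G(z)=\frac12\int\cot\frac{x-z}2\,d\mu(x)$.
\end{itemize}
\end{theorem}

The threshold $1$ in (i) cannot be lowered, since $(z-1)^n$ keeps a root of multiplicity $n-k$.

\section{The randomized derivation model on the real line}\label{sec:line}
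We apply the map $x\mapsto\rho(x-E)$, so that $E=0$ and $\rho=1$. Put
$$m_*=h+i\pi,\qquad \omega=-1/m_*,\qquad\text{so that}\quad \Im\omega=\pi|\omega|^2 .$$
The saddle point becomes $k\omega$. We work under the following assumption, which leaves some room for error: $P$ has $n>k$ simple real roots, and
\begin{equation}\tag{H}\label{H}
|h|\leq1/c,\qquad |m_0(k\omega)-m_*|\leq k^{-1/3},\qquad |1-k\omega^2m_0'(k\omega)|\geq c .
\end{equation}
We may assume that $k$ is large. Choose any integer $\ell$ with $\frac12k^{1/600}\leq\ell\leq k^{1/600}$, and set
$$T=\ell^7,\qquad L=T^{12},\qquad L'=\lfloor e^hL\rfloor,\qquad J=\{-L,\dots,L'\},\qquad s_0=k-T.$$
Note that $L^2\leq k^{1/3}$. Let $P^\circ(z)=\prod_{j\in J}(z-j)$. Let $\Xi^\circ$ be the point process whose row $q\leq T$ consists of the roots of the $(T-q)$-th randomized derivative of $P^\circ$. We write $\tau_b$ for translation by $b\in\R$. All our theorems rest on the following comparison.

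\begin{proposition}\label{prop:key}
There is $a>0$, depending only on $\sigma$, such that under \eqref{H}
$$\left|\E e^{-\Xi(f)}-\Psi_{h,\ell}(f)\right|\leq Ck^{-a},\qquad\text{where}\quad\Psi_{h,\ell}(f):=\int_0^1\E e^{-(\tau_b\Xi^\circ)(f)}\,db .$$
The constant $C$ depends only on $c$, $f$ and the law of the weights.
\end{proposition}

\subsection{Notation and elementary bounds}
We write $X\lesssim Y$ for $X=O(Y)$. An event holds \emph{with overwhelming probability} if its complement has probability $O(k^{-D})$ for every $D$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\varepsilon>0$ we have $|X|\leq k^\varepsilon Y$ with overwhelming probability. All such bounds are uniform in $P$, in $h$ and in the indices involved, so polynomially many of them hold simultaneously.

Let $m(z)=\sum_jR_j$, where $R_j=(x_j-z)^{-1}$ and the $x_j$ are real, and let $\eta=\Im z>0$. Then
\begin{equation}\label{eq:ward}
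\sum_j|R_j|^2=\frac{\Im m(z)}\eta,\qquad |R_j|\leq\frac1\eta,\qquad |m'(z)|\leq\frac{\Im m(z)}{\eta},\qquad |m''(z)|\leq\frac{2\Im m(z)}{\eta^2}.
\end{equation}
Moving $z$ by at most $\eta/2$ changes $|R_j|$ and $\Im m$ by bounded factors. The interval $[x-1,x+1]$ contains at most $2\Im m(x+i)$ points. By \eqref{eq:ward}, $\eta|m(x+i\eta)|$ is nondecreasing in $\eta$.

These facts have a consequence which we use several times. To prove $m(z)-m_*\prec1/\Im z$ simultaneously for all $z$ with $\Im z\geq1$ in a region of polynomial size, it suffices to prove it at each fixed $z$ with $\Im z\geq k^\varepsilon$, for every $\varepsilon>0$. Indeed, monotonicity handles smaller values of $\Im z$, and we can then use a grid of mesh $1/2$.

Let $\F_s$ be the $\sigma$-field generated by the first $s$ steps. When the step from $s$ to $s+1$ is understood, we denote its weights by $\gamma_j=1+\xi_j$ and put
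$$g_s(z)=\sum_j\frac{\gamma_j}{x_j(s)-z}=m_s(z)+\Delta_s(z),\qquad \Delta_s(z)=\sum_j\frac{\xi_j}{x_j(s)-z}.$$
Then $P_{s+1}$ is a real multiple of $P_sg_s$, and hence
\begin{equation}\label{eq:step}
m_{s+1}=m_s-g_s'/g_s .
\end{equation}
The new roots are the zeros of $g_s$. We label them so that $x_j(s)<x_j(s+1)<x_{j+1}(s)$.

For $\F_s$-measurable $v_j$ and $\kappa\geq2$, the inequalities of Burkholder and Minkowski give, conditionally on $\F_s$,
\begin{equation}\label{eq:conc}
\Big\|\sum_j\xi_jv_j\Big\|_{L^\kappa}\leq C_\kappa\Big(\sum_j|v_j|^2\Big)^{1/2},\qquad \Big\|\sum_j\gamma_j|v_j|\Big\|_{L^\kappa}\leq C_\kappa\sum_j|v_j| .
\end{equation}
In particular, if $\Im m_s(z)\lesssim1$, the conditional $L^\kappa$ norms of $\Delta_s(z)$ and $\Delta_s'(z)$ are $O(\eta^{-1/2})$ and $O(\eta^{-3/2})$.

\subsection{The local law}
The first lemma does not assume \eqref{H}.

\begin{lemma}\label{lem:char}
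Fix $A,\varepsilon>0$. Let $\zeta\in\HH$ satisfy $\Im\zeta\leq Ak$, $|m_0(\zeta)|\leq A$ and $\Im m_0(\zeta)\geq1/A$. Put $z_s=\zeta+s/m_0(\zeta)$ and $\eta_s=\Im z_s$. For all $s<n$ such that $\eta_s\geq k^\varepsilon$,
$$m_s(z_s)-m_0(\zeta)\prec1/\eta_s .$$
\end{lemma}

\begin{proof}
The height $\eta_s$ decreases linearly at a rate of order one, so there are $O(k)$ times to consider. Fix $0<\delta<\varepsilon/2$. Define $\zeta_0=\zeta$ and $\zeta_{s+1}=\zeta_s+1/m_s(\zeta_s)$, up to the first time $S$ at which $|m_S(\zeta_S)-m_0(\zeta)|>k^\delta/\eta_S$. For $s\leq S$,
\begin{equation}\label{eq:drift}
|\zeta_s-z_s|\lesssim\sum_{s'<s}k^\delta/\eta_{s'}\lesssim k^\delta\log k=o(\eta_s).
\end{equation}
Let $s<S$, and write $m,m',\Delta,\Delta'$ for the values of $m_s,m_s',\Delta_s,\Delta_s'$ at the $\F_s$-measurable point $\zeta_{s+1}$. Both $|m|$ and $\Im m$ are of order one. Taylor's formula and \eqref{eq:ward} give $m_s(\zeta_s)=m-m'/m+O(\eta_s^{-2})$. By \eqref{eq:step},
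$$m_{s+1}(\zeta_{s+1})-m_s(\zeta_s)=\frac{m'}m-\frac{m'+\Delta'}{m+\Delta}+O(\eta_s^{-2})=\frac{m'\Delta-m\Delta'}{m^2}+O_\prec(\eta_s^{-2}).$$
The last fraction, multiplied by the indicator of $\{s<S\}$, is a martingale difference with $L^\kappa$ norms $O(\eta_s^{-3/2})$. Burkholder's inequality gives
$$m_{s\wedge S}(\zeta_{s\wedge S})-m_0(\zeta)\prec\Big(\sum_{s'<s}\eta_{s'}^{-3}\Big)^{1/2}+\sum_{s'<s}\eta_{s'}^{-2}\lesssim\frac1{\eta_s}.$$
Hence $\Prob(S=s)=O(k^{-D})$ for all $D$, and with overwhelming probability the sequence is never stopped. By \eqref{eq:ward} and \eqref{eq:drift}, replacing $\zeta_s$ by $z_s$ costs $O(k^\delta\log k/\eta_s)$. Since $\delta$ is arbitrarily small, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:ll}
Assume \eqref{H}, and let $k-T^2\leq s\leq k$. Simultaneously for $|z|\leq L^2$ with $\Im z\geq1$, and for all intervals $I\subset[-L^2/4,L^2/4]$,
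\begin{equation}\label{eq:ll}
m_s(z)-m_*\prec\frac1{\Im z},\qquad \#\{j:x_j(s)\in I\}=|I|+O_\prec(1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{H} and \eqref{eq:ward}, there is a disc of fixed radius around $\omega$ on which $M(v)=m_0(kv)$ satisfies $\Im M\geq1$ and $M,M',M''=O(1)$. The function $\Phi(v)=v+s/(kM(v))$ has a bounded second derivative on this disc, and $\Phi(\omega)=O(k^{-1/3})$, $|\Phi'(\omega)|\geq c/2$. For $|z|\leq2L^2$, the inverse function theorem therefore gives $v=\omega+O(k^{-1/3})$ with $\Phi(v)=z/k$. If $\Im z\geq k^\varepsilon$, Lemma \ref{lem:char} with $\zeta=kv$ yields
$$m_s(z)=M(v)+O_\prec(1/\Im z)=m_*+O(k^{-1/3})+O_\prec(1/\Im z).$$
This proves the first bound.

Let $I$ have endpoints $E_1<E_2$. Integrating $m_s-m_*$ around the rectangle $[E_1,E_2]\times[1,L^2/4]$, we get
$$\sum_j\frac1\pi\int_I\frac{dy}{(x_j(s)-y)^2+1}=\frac1\pi\int_I\Im m_s(y+i)\,dy=|I|+O_\prec(1).$$
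The term of a root $x$ differs from $\mathbf 1_I(x)$ by $O\big((1+|x-E_1|)^{-1}+(1+|x-E_2|)^{-1}\big)$. Each unit interval in $[-L^2/2,L^2/2]$ contains $O_\prec(1)$ roots, so these roots contribute a total error $O_\prec(1)$. For $|x|>L^2/2$ the term is $O(L^2/x^2)$, and such terms add up to $O(\Im m_s(iL^2))\prec1$.
\end{proof}

\subsection{Deleting the distant roots}
For $s\leq k$, define
$$r=r_s=k-s+\ell,\qquad Z_s=r_s\,\omega,\qquad p_s(x)=\Im\frac1{x-Z_s}.$$
Thus $Z_{s+1}=Z_s-\omega$. The \emph{phase} is the $\F_{s_0}$-measurable variable $\theta\in[0,1)$ given by
\begin{equation}\label{eq:theta}
\pi\theta\equiv\arg P_{s_0}(Z_{s_0})-\arg P^\circ(Z_{s_0})\pmod\pi .
\end{equation}
For $1\leq|z|\leq\sqrt L$ in $\HH$ we have $\int_{-L}^{L'}(x-z)^{-1}dx=m_*+O(|z|/L)$. Comparing a sum with this integral shows that
\begin{equation}\label{eq:lattice}
\text{if }\ \max_{j\in J}|x_j-j|\prec1,\ \text{ then }\ \sum_{j\in J}\frac1{x_j-z}-m_*\prec\frac1{\Im z}\qquad(|z|\leq\sqrt L,\ \Im z\geq1).
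\end{equation}

\begin{lemma}\label{lem:label}
The roots $x_j=x_j(s_0)$ can be labelled increasingly by consecutive integers, in an $\F_{s_0}$-measurable way, so that with overwhelming probability the labels include $J$, and
\begin{gather}
\max_{j\in J}|x_j-j|\prec1,\label{eq:rig}\\
\sum_{j\notin J}x_j^{-2}\prec L^{-1},\qquad \sum_{j\notin J}x_j^{-1}\prec L^{-1/2},\label{eq:far}\\
\sum_{j\in J}p_{s_0}(j)\,(x_j-j-\theta)\prec T^{-1}.\label{eq:mean}
\end{gather}
\end{lemma}

\begin{proof}
First give the label $0$ to the smallest nonnegative root. By Lemma \ref{lem:ll}, $x_j-j\prec1$ for $|j|\leq L^2/5$. So \eqref{eq:rig} holds, and it still holds after the labels are shifted by $O_\prec(1)$.

For any such labelling, the first sum in \eqref{eq:far} is $O(\Im m_{s_0}(iL)/L)\prec1/L$. Subtracting \eqref{eq:lattice} from \eqref{eq:ll} at $z=i\sqrt L$ gives $\sum_{j\notin J}(x_j-i\sqrt L)^{-1}\prec L^{-1/2}$. Replacing $i\sqrt L$ by $0$ costs at most $\sqrt L\sum_{j\notin J}x_j^{-2}$. This proves \eqref{eq:far}.

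Write $Z=Z_{s_0}$ and $p=p_{s_0}$. Modulo $\pi$, the roots with $j\notin J$ contribute $\sum_{j\notin J}\arg(1-Z/x_j)\prec TL^{-1/2}$ to \eqref{eq:theta}. The derivative of $x\mapsto\arg(x-Z)$ is $p(x)$, and $\sum_j|j-Z|^{-2}\lesssim1/T$. Taylor's formula therefore gives
$$\sum_{j\in J}p(j)(x_j-j)=\pi(\theta+N)+O_\prec(1/T)$$
for an $\F_{s_0}$-measurable integer $N\prec1$. Now give the label $j+N$ to the root $x_j$. We have $\sum_{j\in J}p(j)=\pi+O(1/T)$ and $\sum_j|p(j+N)-p(j)|\prec1/T$, and each term near the ends of $J$ is $O_\prec(T/L^2)$. So the left side changes by $-\pi N+O_\prec(1/T)$, and \eqref{eq:mean} follows.
\end{proof}

From now on we use this labelling. Let $\tilde x_j(s)$, for $s_0\leq s\leq k$ and $j\in J_s:=\{-L,\dots,L'-(s-s_0)\}$, be the roots obtained by starting from $(x_j)_{j\in J}$ at time $s_0$. The root $\tilde x_j(s)$ receives the same weight as $x_j(s)$. Let $\tilde\Xi$ be the point process with rows $\tilde x(k-q)$, $q\leq T$. On the negligible event where some label in $J$ is missing or $\max_J|x_j-j|>T$, we start instead from $\tilde x_j(s_0)=j$, with additional independent weights if needed.

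\begin{lemma}\label{lem:trunc}
We have $\Xi(f)-\tilde\Xi(f)\prec1/T$.
\end{lemma}

\begin{proof}
We work outside the negligible event above. By interlacing, $x_j(s)$ and $\tilde x_j(s)$ lie in $[x_j,x_{j+s-s_0}]$ for $j\in J_s$. Both are therefore within $2T$ of $j$, and $d_j(s):=x_j(s)-\tilde x_j(s)$ is $O(T)$.

For $j\notin J_s$, pair $x_j(s)$ with $x_j(s+1)$ if $j<0$, and with $x_{j-1}(s+1)$ if $j>0$. The intervals spanned by these pairs are disjoint, and their distance from $0$ is at least of order $L$. So in one step the two sums in \eqref{eq:far}, taken over $j\notin J_s$, change by $O(L^{-2})$ and $O(L^{-1})$. Thus \eqref{eq:far} remains valid up to time $k$. By \eqref{eq:conc}, simultaneously for $|y|\leq2\sqrt L$,
$$H_s(y):=\sum_{j\notin J_s}\frac{\gamma_j}{x_j(s)-y}=\sum_{j\notin J_s}\frac{1+\xi_j}{x_j(s)}+O\Big(\sqrt L\sum_{j\notin J_s}\frac{\gamma_j}{x_j(s)^2}\Big)\prec L^{-1/2}.$$

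Let $|i|\leq\sqrt L$, $y=x_i(s+1)$ and $\tilde y=\tilde x_i(s+1)$. Subtracting the equations which define $y$ and $\tilde y$ gives
$$\sum_{j\in J_s}b_j\big(d_j(s)-d_i(s+1)\big)=H_s(y),\qquad b_j=\frac{\gamma_j}{(x_j(s)-y)(\tilde x_j(s)-\tilde y)}.$$
The two factors in the denominator have the same sign, so $b_j>0$. The terms with $|j-i|\leq T$ show that $\sum_jb_j\gtrsim1/T$ with overwhelming probability. With $W=\sqrt L/(2T)=T^5/2$, we also have $\sum_{|j-i|>W}b_j\prec1/W$. Let $D_s$ be the maximum of $|d_i(s)|$ over $|i|\leq\sqrt L-(s-s_0)W$. Then $D_{s_0}=0$ and
$$D_{s+1}\leq D_s+O_\prec\big(T^2/W+TL^{-1/2}\big)=D_s+O_\prec(T^{-3}).$$
Hence $d_i(s)\prec T^{-2}$ for $|i|\leq\sqrt L/2$ and $s\leq k$. Only labels $i=O(T)$ contribute to $\Xi(f)$ and $\tilde\Xi(f)$, and the lemma follows.
\end{proof}

\subsection{Coupling with an arithmetic progression}
We realize $\Xi^\circ$ by starting from $P^\circ$ at time $s_0$ and using the same weights as for $\tilde\Xi$. Then $\Xi^\circ$ is independent of $\theta$.

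\begin{lemma}\label{lem:couple}
We have $\E\big|\tilde\Xi(f)-(\tau_\theta\Xi^\circ)(f)\big|\lesssim\ell^{-1/3}$.
\end{lemma}

\begin{proof}
For $\nu\in[0,1]$, start at time $s_0$ from
$$x_j^\nu(s_0)=(1-\nu)(j+\theta)+\nu\,\tilde x_j(s_0),\qquad j\in J,$$
and use the same weights for all $\nu$. The roots remain simple, so they are smooth in $\nu$. Put $u_j(s)=\partial_\nu x^\nu_j(s)$. We fix $\nu$ and drop it from the notation. In this proof $x_j(s)$, $m_s$ and $g_s$ refer to the interpolated system, and all bounds are uniform in $\nu$.

We first check that
\begin{equation}\label{eq:llnu}
m_s(z)-m_*\prec1/\Im z\qquad(s_0\leq s\leq k,\ |z|\leq T^2,\ \Im z\geq1).
\end{equation}
Let $\Im z\geq k^\varepsilon$ and $\zeta=z+(s-s_0)\omega$. By \eqref{eq:lattice}, $m_{s_0}(\zeta)=m_*+O_\prec(1/\Im\zeta)$, and so $\zeta+(s-s_0)/m_{s_0}(\zeta)=z+O_\prec(1)$. Now \eqref{eq:llnu} follows from Lemma \ref{lem:char}, applied conditionally on $\F_{s_0}$, and from \eqref{eq:ward}.

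We will show that $u$ becomes small near the origin by studying
$$B_s=\sum_jp_s(x_j(s))\,u_j(s),\qquad V_s=\sum_jp_s(x_j(s))\,u_j(s)^2 .$$

\emph{Step 1: the linearized map.} Fix $s_0\leq s<k$, and write $x_j=x_j(s)$, $y_i=x_i(s+1)$, $g=g_s$ and $u=u(s)$. Differentiating $g(y_i)=0$ gives $u(s+1)=Ku$, where
$$K_{ij}=\frac{\partial y_i}{\partial x_j}=\frac{\alpha_i\gamma_j}{(x_j-y_i)^2},\qquad \alpha_i=\frac1{g'(y_i)}>0 .$$
The rows of $K$ sum to one. Hence $\|u(s)\|_\infty\leq\|u(s_0)\|_\infty$, which is $O_\prec(1)$ and is always at most $T+1$. In particular $B_s$ and $V_s$ are bounded by a fixed power of $k$, so negligible events do not affect the expectations below.

The logarithmic derivative in $x_j$ of the identity $(\sum_l\gamma_l)\prod_i(z-y_i)=-g(z)\prod_l(z-x_l)$ is
\begin{equation}\label{eq:Kres}
\sum_i\frac{K_{ij}}{y_i-z}=R_j-\frac{\gamma_jR_j^2}{g(z)},\qquad R_j=\frac1{x_j-z}.
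\end{equation}
Take $z=Z_{s+1}$ and $\eta=\Im z=(r-1)\Im\omega$, and write $p=p_s$, $p^+=p_{s+1}$, $\Delta=\Delta_s(z)$. We have $p^+=(1+O(1/r))\,p$, $p\lesssim1/r$ and $|R_j|^2\lesssim p(x_j)/r$. By \eqref{eq:llnu} and \eqref{eq:conc},
$$-\frac1{g(z)}=\omega+\omega^2\Delta+O_\prec(1/r).$$
Also $(x_j-Z_s)^{-1}=R_j+\omega R_j^2+O(|R_j|^3)$. Inserting these expansions in \eqref{eq:Kres}, we obtain for any real $\F_s$-measurable vector $v$
\begin{multline}\label{eq:transport}
\sum_ip^+(y_i)(Kv)_i-\sum_jp(x_j)v_j\\
=\Im\sum_jv_jR_j^2\big(\omega\xi_j+\omega^2\Delta+\omega^2\xi_j\Delta\big)+O_\prec\Big(r^{-2}\sum_jp(x_j)|v_j|\Big).
\end{multline}

\emph{Step 2: the mean stays small.} Take $v=u$ in \eqref{eq:transport}. The terms with $\omega\xi_j+\omega^2\Delta$ form a martingale difference, whose $L^\kappa$ norms are $O(k^\varepsilon r^{-3/2})$ for every $\varepsilon>0$. The other terms are $O_\prec(r^{-2})$. By \eqref{eq:rig} and \eqref{eq:mean}, $B_{s_0}\prec1/T$. Burkholder's inequality gives
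\begin{equation}\label{eq:B}
B_s\prec1/r_s .
\end{equation}

\emph{Step 3: dissipation.} Take $v_j=u_j^2$ in \eqref{eq:transport}. The first term on the right has conditional mean $\sigma^2\Im(\omega^2\sum_ju_j^2R_j^3)=O(r^{-2}V_s)$. Therefore, for every $\varepsilon>0$ and large $k$,
\begin{equation}\label{eq:V1}
\E V_{s+1}+\E\mathcal D\leq(1+k^\varepsilon r^{-2})\,\E V_s+k^{-1},
\end{equation}
where
$$\mathcal D=\sum_ip^+(y_i)\big[(K(u^2))_i-(Ku)_i^2\big]=\sum_{i,j}p^+(y_i)\,\frac{\alpha_i\gamma_j}{(x_j-y_i)^2}\,\big(u_j-(Ku)_i\big)^2 .$$
The map $x\mapsto1/(x-z)$ sends $\R$ into a circle of diameter $1/\eta$. So $|x-y|\leq|x-z||y-z|/\eta$ for real $x$ and $y$, that is, $(x-y)^{-2}\geq p^+(x)p^+(y)$. It follows that
\begin{equation}\label{eq:diss}
\mathcal D\geq\Big(\sum_i\alpha_i\,p^+(y_i)^2\Big)\cdot\min_{b\in\R}\sum_j\gamma_j\,p^+(x_j)(u_j-b)^2 .
\end{equation}

The first factor can be computed exactly. The function $F=-1/g$ is the sum of a real affine function and $\sum_i\alpha_i/(y_i-z)$. Since $2(\Im R)^2=|R|^2-\Re R^2$ for every complex number $R$, and the affine part cancels,
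$$\sum_i\alpha_i\,p^+(y_i)^2=\frac12\Big(\frac{\Im F(z)}\eta-\Re F'(z)\Big)=\frac1{2r}+O_\prec(r^{-3/2}).$$
Here we used $F(z)=\omega+O_\prec(r^{-1/2})$ and $F'(z)=g'(z)/g(z)^2\prec r^{-3/2}$. The latter bound holds because $m_s'(z)\prec r^{-2}$, by \eqref{eq:llnu} and Cauchy's estimate.

The minimum in \eqref{eq:diss} equals
$$\sum_j\gamma_jp^+(x_j)u_j^2-\frac1{\Im g(z)}\Big(\sum_j\gamma_jp^+(x_j)u_j\Big)^2,$$
and $\Im g(z)=\pi+O_\prec(r^{-1/2})$. So with overwhelming probability
$$\mathcal D\geq\frac2{5r}\Big[\sum_j\gamma_jp^+(x_j)u_j^2-\Big(\sum_j\gamma_jp^+(x_j)u_j\Big)^2\Big].$$
By \eqref{eq:B}, $\sum_jp^+(x_j)u_j\prec1/r$. Hence the conditional mean of the bracket is
$$\sum_jp^+(x_j)u_j^2-\sigma^2\sum_jp^+(x_j)^2u_j^2-\Big(\sum_jp^+(x_j)u_j\Big)^2=\big(1+O(1/r)\big)V_s+O_\prec(r^{-2}).$$
Recall that $r\geq\ell$, which is a positive power of $k$. Together with \eqref{eq:V1}, this gives for every $\varepsilon>0$ and large $k$
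$$\E V_{s+1}\leq\Big(1-\frac1{3r_s}\Big)\E V_s+k^\varepsilon r_s^{-3}.$$

\emph{Step 4: conclusion.} We iterate this inequality from $\E V_{s_0}\leq k^\varepsilon$. For bounded $q$ we get
$$\E V_{k-q}\lesssim k^\varepsilon\big((\ell/T)^{1/3}+\ell^{-2}\big)=2k^\varepsilon\ell^{-2}.$$
On the support of $f(q,\cdot)$ we have $p_{k-q}\gtrsim1/\ell$, and by \eqref{eq:llnu} this support contains $O_\prec(1)$ roots. By the Cauchy--Schwarz inequality,
$$\E\Big|\partial_\nu\sum_jf\big(q,x_j^\nu(k-q)\big)\Big|\lesssim\big(k^\varepsilon\ell\,\E V_{k-q}\big)^{1/2}\lesssim k^\varepsilon\ell^{-1/2}.$$
Summing over $q$ and integrating over $\nu\in[0,1]$ proves the lemma.
\end{proof}

\subsection{Equidistribution of the phase}
This is the only step which needs $\sigma>0$. We return to the original polynomial.

\begin{lemma}\label{lem:phase}
We have $\sup_{0\leq b\leq1}|\Prob(\theta\leq b)-b|\lesssim T^{-1/10}+T^{-\sigma^2}\log T$.
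\end{lemma}

\begin{proof}
Let $k-T^2\leq s<s_0$. Put $z=Z_{s+1}$, $e_s=m_s(z)-m_*$ and $\Delta_s=\Delta_s(z)$. By Lemma \ref{lem:ll}, $e_s\prec1/r$, and $m_s'\prec r^{-2}$ on the segment $[Z_{s+1},Z_s]$. Therefore, for suitable branches of the logarithm,
\begin{align*}
\log P_s(Z_{s+1})-\log P_s(Z_s)&=\omega\,m_s(z)+O_\prec(r^{-2})=-1+\omega e_s+O_\prec(r^{-2}),\\
\log g_s(z)&=\log m_*-\omega(e_s+\Delta_s)-\tfrac12\omega^2\Delta_s^2+O_\prec(r^{-3/2}).
\end{align*}
The terms with $e_s$ cancel in the sum. With $X_s=-\Im(\omega\Delta_s)$, we get modulo $\pi$
$$\arg P_{s+1}(Z_{s+1})-\arg P_s(Z_s)\equiv\arg m_*+X_s-\tfrac12\Im(\omega^2\Delta_s^2)+O_\prec(r^{-3/2}).$$
The $\F_s$-measurable event $\{|e_s|\leq r^{-1/2},\ |m_s'(z)|\leq r^{-3/2}\}$ has overwhelming probability, and we replace $\Delta_s$ and $X_s$ by $0$ outside it. On this event, the conditional $L^\kappa$ norms of $\Delta_s$ are $O(r^{-1/2})$, and
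\begin{equation}\label{eq:var}
\begin{aligned}
\E[\Delta_s^2\mid\F_s]&=\sigma^2m_s'(z)=O(r^{-3/2}),\\
\E[X_s^2\mid\F_s]&=\frac{\sigma^2}2\Big(|\omega|^2\,\frac{\Im m_s(z)}{\Im z}-\Re\big(\omega^2m_s'(z)\big)\Big)=\frac{\sigma^2}{2r}+O(r^{-3/2}).
\end{aligned}
\end{equation}
The first line and Burkholder's inequality give $\sum_s\Delta_s^2\prec T^{-1/2}$. Hence
$$\pi\theta\equiv Y+\sum_{s=k-T^2}^{s_0-1}X_s+O_\prec(T^{-1/2})\pmod\pi,$$
where $Y$ is $\F_{k-T^2}$-measurable.

For an integer $1\leq\lambda\leq T^{1/10}$, let $\chi_s=\E\exp\big(2i\lambda(Y+\sum_{k-T^2\leq s'<s}X_{s'})\big)$. By \eqref{eq:var} and Taylor's formula,
$$\chi_{s+1}=\big(1-\lambda^2\sigma^2/r_s\big)\chi_s+O(\lambda^3r_s^{-3/2}).$$
The factors lie in $[0,1]$, and $r_s$ decreases from $T^2+\ell$ to $T+\ell$. We conclude that $|\E e^{2\pi i\lambda\theta}|\lesssim T^{-\sigma^2}+T^{-1/5}$. The Erd\H{o}s--Tur\'an inequality, with frequencies up to $T^{1/10}$, completes the proof.
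\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $\psi(b)=\E e^{-(\tau_b\Xi^\circ)(f)}$. Since $\theta$ and $\Xi^\circ$ are independent, Lemmas \ref{lem:trunc} and \ref{lem:couple} give $\E e^{-\Xi(f)}=\E\psi(\theta)+O(\ell^{-1/3})$. By \eqref{eq:llnu} for $\nu=0$, we have $|\psi'|\lesssim k^\varepsilon$ on $[0,1]$ for every $\varepsilon>0$. Finally,
$$\E\psi(\theta)-\int_0^1\psi(b)\,db=\int_0^1\psi'(b)\big(b-\Prob(\theta\leq b)\big)\,db,$$
and we apply Lemma \ref{lem:phase}.
\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P^\flat$ be the polynomial whose roots are the integers in $[-k^2,e^hk^2]$. Its Stieltjes transform is $m_*+O(1/k)$ on a disc of radius of order $k$ around $k\omega$. So, for large $k$ and small $c$, it satisfies \eqref{H}. This remains true if its roots are translated by $b$ with $|b|\leq L$, or if $h$ is replaced in \eqref{H} by any $h'$ with $|h'-h|\leq k^{-1/2}$.

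Given $\ell\leq\ell'\leq2\ell$, apply Proposition \ref{prop:key} to $P^\flat$ with $k=(\ell')^{600}$, once for $\ell$ and once for $\ell'$. We get $|\Psi_{h,\ell}(f)-\Psi_{h,\ell'}(f)|\lesssim\ell^{-600a}$. Summing over dyadic scales shows that $\Psi_{h,\ell}(f)$ has a limit $\Psi_h(f)$, and that
\begin{equation}\label{eq:final}
\big|\E e^{-\Xi(f)}-\Psi_h(f)\big|\lesssim k^{-a}\qquad\text{whenever \eqref{H} holds.}
\end{equation}
Applying \eqref{eq:final} to $P^\flat$ with $h$ and with $h'$ shows that $\Psi_h(f)$ is continuous in $h$.

Next we show that $\Psi_h$ is a Laplace functional. Let $\Xi$ be built from $P^\flat$. By \eqref{eq:final}, $\E e^{-(\tau_b\Xi)(f)}\to\Psi_h(f)$ uniformly in $|b|\leq L$. By the counting estimate in \eqref{eq:ll}, with overwhelming probability
$$\frac1L\int_0^L\big(1-e^{-(\tau_b\Xi)(f)}\big)\,db\leq\frac1L\int_0^L(\tau_b\Xi)(f)\,db\leq(1+o(1))\sum_q\int f(q,x)\,dx .$$
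Hence $1-\Psi_h(f)\leq\sum_q\int f(q,x)\,dx$, and $\Psi_h(\delta f)\to1$ as $\delta\to0$. The processes $\Xi$ are therefore tight as $k\to\infty$. Every limit point has Laplace functional $\Psi_h$, so they converge to a point process $\Pi_h$. The processes $\tau_b\Xi$ have the same limit, so $\Pi_h$ is translation invariant.

Finally, let $E$ be a $c$-bulk point for $(P,k)$. After rescaling, $w$ becomes $k\omega$, and we have $m_0(k\omega)=m_*$ and $|h|\leq\pi/c$. If the roots are simple, \eqref{H} holds with a smaller $c$, and \eqref{eq:final} is the required estimate. Otherwise we apply \eqref{eq:final} to small perturbations of $P$, and use the continuity of $\E e^{-\Xi(f)}$ in the roots.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sine}]
Write $h=\pi\cot\varphi$ with $0<\varphi<\pi$. Let the roots of $P$ form a G$\beta$E of size $2k$, and put
$$E=-2\sqrt k\cos\varphi,\qquad \rho=\frac{\sqrt k\sin\varphi}\pi,\qquad w=-\sqrt k\,(e^{i\varphi}+2e^{-i\varphi}).$$
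The Stieltjes transform $M$ of the corresponding semicircle measure of mass $2k$ satisfies $M^2+zM+2k=0$. Hence
$$M(w)=\sqrt k\,e^{i\varphi}=\frac k{E-w}=\rho(h+i\pi),\qquad \frac{kM'(w)}{M(w)^2}=\frac1{2-e^{2i\varphi}}\neq1 .$$
By (G3) and an integration by parts, both $(m_0(w)-M(w))/\rho$ and $m_0'(w)-M'(w)$ are $O(\sqrt{\log k}/k)$ in $L^2$. So the rescaled roots satisfy \eqref{H} with probability tending to one. Conditioning on them and using \eqref{eq:final}, we see that $\Xi$ converges to $\Pi_h$. By (G1), the rows of $\Xi$ are the rescaled rows of sizes $k,k+1,\dots$ of the Hermite $\beta$ corners process. We conclude by (G2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:macro}]
Let $\Phi(v)=v+t/G(v)$. The measure $\mu$ is not a point mass, since otherwise $\Im\Phi(w)=(1-t)\Im w\neq0$. The equation $\Im\Phi(w)=0$ reads $t\int|x-w|^{-2}d\mu=|G(w)|^2$. Therefore
$$\left|\frac{tG'(w)}{G(w)^2}\right|=\frac{\big|\int(x-w)^{-2}\,d\mu\big|}{\int|x-w|^{-2}\,d\mu}<1,$$
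and $\Phi'(w)\neq0$. The functions $\Phi_n(v)=v+k/m_0(v)$ converge to $\Phi$ locally uniformly in $\HH$. By Hurwitz's theorem there are $w_n\to w$ with $\Phi_n(w_n)=E$ and $\Phi_n'(w_n)\to\Phi'(w)$. So $E$ is a $c$-bulk point for a fixed $c$ and all large $n$, with density $(1+o(1))\rho$ and tilt $h+o(1)$. Theorem \ref{thm:main} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iid}]
Rescale by $x\mapsto\rho(x-E)$, and suppose that $k\to\infty$. For each $v\in\HH$,
$$\E m_0(kv)=\frac n\rho\,G\Big(E+\frac{kv}\rho\Big)\longrightarrow m_*,\qquad \operatorname{Var}m_0(kv)\leq\frac{\E\Im m_0(kv)}{k\Im v}\longrightarrow0 .$$
By Vitali's theorem, every subsequence has a further subsequence along which, almost surely, $m_0(kv)\to m_*$ locally uniformly in $v$. Then $v+1/m_0(kv)$ has a zero tending to $\omega$, at which its derivative tends to $1$. So $0$ is a $c$-bulk point with density $1+o(1)$ and tilt $h+o(1)$. Theorem \ref{thm:main}, applied conditionally on the roots, shows that $\Xi$ converges to $\Pi_h$.

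Conversely, suppose that $k$ is constant along a subsequence. Since $\E m_0(z)\to m_*$ for each fixed $z$, the intensity measure of the rescaled roots of $P$ tends vaguely to Lebesgue measure. These roots therefore converge to a Poisson process. By interlacing, $k$ derivatives change the number of roots in $[0,R]$ by at most $k$. In any limit, this number thus has fluctuations of order $\sqrt R$ for large $R$. By (G3), the limit is not $\mathrm{Sine}_\beta$.
\end{proof}

\section{The circular variant of the randomized derivative model}\label{sec:circle}
\begin{proof}[Proof of Theorem \ref{thm:circle}]
As before, we may assume that the roots are simple. After rescaling, their arguments form a sequence with $x_{j+n}=x_j+\Lambda$, where $\Lambda=2\pi\rho$. Since $\rho\Im w=k\Im\omega$ and $\Im w\leq1/c$, we have $\Lambda\gtrsim k$. Extend the weights $n$-periodically, understand sums and products over $j\in\mathbb Z$ as symmetric limits, and put
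$$P_s(z)=\prod_{j=1}^n\sin\frac{\pi(z-x_j(s))}\Lambda .$$
By the partial fraction expansion of the cotangent, $m_s=-P_s'/P_s$, and the new roots are the zeros of $g_s$. They interlace with the old ones, and $P_{s+1}$ is a real multiple of $P_sg_s$. The deterministic arguments of Section \ref{sec:line} therefore apply unchanged. In Lemma \ref{lem:label}, we use the product formula for the sine to expand $\arg P_{s_0}$.

Since $L=o(\Lambda)$, the indices in $J$ are distinct modulo $n$. So the truncated and interpolated systems have independent weights, and they are exactly the systems on the line studied above. The periodicity of the weights only matters in the sums $\Delta_s(z)$, $\Delta_s'(z)$ and $\sum_{j\notin J_s}\xi_j/x_j(s)$, where we always have $\Im z\lesssim k\lesssim\Lambda$.

In each of these sums, group the terms by residue class modulo $n$. Attach each class to its representative with $x_j(s)-\Re z\in[-\Lambda/2,\Lambda/2)$, taking $z=0$ for the third sum. For this representative,
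$$|R_j|\gtrsim\Lambda^{-1},\qquad \sum_{l\neq0}R_{j+ln}=O(\Lambda^{-1}),\qquad \sum_{l\neq0}|R_{j+ln}|^2=O(\Lambda^{-2}).$$
The grouped coefficients of $\Delta_s$ and $\Delta_s'$ are thus $O(|R_j|)$ and $O(|R_j|^2)$, and the bounds on their moments are unchanged. Moreover,
$$\frac n{\Lambda^2}\lesssim\sum_j\frac1{|x_j(0)-k\omega|^2}\lesssim\frac1k .$$
So grouping changes each vector of coefficients by $O(k^{-1/2})$ in $\ell^2(\mathbb Z)$. This adds $O_\prec(k^{-1/2})$ to the bound on $H_s$ in Lemma \ref{lem:trunc}, and $O(k^{-1/2})$ to the moments in \eqref{eq:var}. Both corrections are smaller than the errors already present. Hence Proposition \ref{prop:key} holds with the same $\Psi_{h,\ell}$, and the estimate of Theorem \ref{thm:main} follows.

(i) We return to the original scale. For real $x$ and $\eta=\Im v>0$, the number $R=\cot\frac{x-v}2$ satisfies
$$\Im R=\frac{\sinh\eta}{\cosh\eta-\cos(x-\Re v)},\qquad |R|^2=\frac{\cosh\eta+\cos(x-\Re v)}{\cosh\eta-\cos(x-\Re v)} .$$
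It follows that
\begin{equation}\label{eq:cot}
\Im R\geq\tanh(\eta/2),\qquad \Im R\geq\tanh(\eta/2)\,|R|^2 .
\end{equation}
Let $t=k/n$ and $F(v)=E-k/m_0(v)$. Averaging \eqref{eq:cot} over the roots gives
$$\Im F(v)\geq2t\tanh(\eta/2),\qquad |F(v)-E|\leq2t\coth(\eta/2).$$
As $t>1$, there is $\eta_0>0$ with $2t\tanh(\eta_0/2)>\eta_0$. Then $F$ maps the half-plane $\{\Im v>\eta_0\}$ into a compact subset of itself. Up to translation by $E$, this subset depends only on the range of $t$. By the Schwarz--Pick lemma, $F$ has a fixed point $w$ in this subset, and $|F'(w)|$ is bounded away from $1$. Since $F'=km_0'/m_0^2$, this proves (i).

(ii) Condition on the roots at time $k-An$, where $A\geq2$ is an integer, and apply (i) with $t=A$ and $\eta_0=1$. Then $\Im w\geq2A\tanh(1/2)$. As $A\to\infty$, the density is therefore $(1+o(1))n/2\pi$ and the tilt is $o(1)$, uniformly in the roots. It remains to let $A$ tend to infinity slowly enough with $n$, and to use the continuity of $\Pi_h$ in $h$.

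(iii) The first part of the proof of Theorem \ref{thm:iid} applies. The variance is bounded using \eqref{eq:cot}, and $\Im w=O(k/n)$ is bounded.
\end{proof}

\section{Conclusion and Future Directions}\label{sec:concl}
On the line and on the circle, the local statistics of a high randomized derivative depend on the polynomial only through a density and a tilt. For Gamma weights they are those of $\mathrm{Sine}_\beta$. So the parameter $\beta$, which does not affect the limiting measure, determines the behavior at the scale of the spacing.

Several questions remain open. For other weights we have constructed $\Pi_h$ but not described it. We expect its repulsion at short distances to depend on the law of $\gamma$ near $0$, and not only on $\sigma^2$. We do not know whether its rows depend on $h$. Our exponent $a$ is very small, and we have not tried to optimize it. Finally, the proof relies on interlacing and on the positivity of $K$, so it does not apply to roots spread over a region of the plane.

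\begin{thebibliography}{99}
\bibitem{ANP} J. Angst, O. Nguyen and G. Poly, \emph{Convergence of higher derivatives of random polynomials with independent roots}, arXiv:2601.01212.
\bibitem{AGP} O. Arizmendi, J. Garza-Vargas and D. Perales, \emph{Finite free cumulants: multiplicative convolutions, genus expansion and infinitesimal distributions}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem{AN} T. Assiotis and J. Najnudel, \emph{The boundary of the orbital beta process}, Mosc. Math. J. 21 (2021).
\bibitem{BB1} S. Belinschi and H. Bercovici, \emph{Atoms and regularity for measures in a partially defined free convolution semigroup}, Math. Z. 248 (2004).
\bibitem{BB2} S. Belinschi and H. Bercovici, \emph{Partially defined semigroups relative to multiplicative free convolution}, Int. Math. Res. Not. (2005).
\bibitem{Bgd} P. Bourgade, \emph{Extreme gaps between eigenvalues of Wigner matrices}, J. Eur. Math. Soc. 24 (2022).
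\bibitem{BEYY} P. Bourgade, L. Erd\H{o}s, H.-T. Yau and J. Yin, \emph{Fixed energy universality for generalized Wigner matrices}, Comm. Pure Appl. Math. 69 (2016).
\bibitem{BH} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem{Bou} C. Boutillier, \emph{The bead model and limit behaviors of dimer models}, Ann. Probab. 37 (2009).
\bibitem{Cue} C. Cuenca, \emph{Universal behavior of the corners of orbital beta processes}, Int. Math. Res. Not. (2021).
\bibitem{FR} D. Farmer and R. Rhoades, \emph{Differentiation evens out zero spacings}, Trans. Amer. Math. Soc. 357 (2005).
\bibitem{For} P. Forrester, \emph{Log-gases and random matrices}, Princeton University Press, 2010.
\bibitem{GN} A. Galligo and J. Najnudel, \emph{Dynamics of roots of randomized derivative polynomials}, arXiv:2503.06650.
\bibitem{GNV} A. Galligo, J. Najnudel and T. Vu, \emph{Anti-concentration applied to roots of randomized derivatives of polynomials}, Electron. J. Probab. 29 (2024); arXiv:2404.12472.
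\bibitem{GM} V. Gorin and A. Marcus, \emph{Crystallization of random matrix orbits}, Int. Math. Res. Not. (2020).
\bibitem{GS} V. Gorin and M. Shkolnikov, \emph{Multilevel Dyson Brownian motions via Jack polynomials}, Probab. Theory Related Fields 163 (2015).
\bibitem{HK} J. Hoskins and Z. Kabluchko, \emph{Dynamics of zeroes under repeated differentiation}, Exp. Math. 32 (2023).
\bibitem{Hua} J. Huang, \emph{Eigenvalues for the minors of Wigner matrices}, arXiv:1907.10214.
\bibitem{HL} J. Huang and B. Landon, \emph{Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials}, Probab. Theory Related Fields 175 (2019).
\bibitem{HXX} J. Huang, S. Xu and Y. Xu, \emph{Dynamical edge universality and the Airy$_\beta$ line ensemble}, arXiv:2611.25364.
\bibitem{Kab} Z. Kabluchko, \emph{Critical points of random polynomials with independent identically distributed roots}, Proc. Amer. Math. Soc. 143 (2015).
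\bibitem{LSY} B. Landon, P. Sosoe and H.-T. Yau, \emph{Fixed energy universality of Dyson Brownian motion}, Adv. Math. 346 (2019).
\bibitem{Met} A. Metcalfe, \emph{Universality properties of Gelfand--Tsetlin patterns}, Probab. Theory Related Fields 155 (2013).
\bibitem{NV1} J. Najnudel and B. Vir\'ag, \emph{The bead process for beta ensembles}, Probab. Theory Related Fields 179 (2021).
\bibitem{NV2} J. Najnudel and B. Vir\'ag, \emph{Uniform point variance bounds in classical beta ensembles}, Random Matrices Theory Appl. 10 (2021); arXiv:1904.00858.
\bibitem{OR} S. O'Rourke, \emph{Repeated differentiation of random polynomials with i.i.d.\ rotationally invariant roots}, arXiv:2609.23909.
\bibitem{PS} R. Pemantle and S. Subramanian, \emph{Zeros of a random analytic function approach perfect spacing under repeated differentiation}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem{Ste} S. Steinerberger, \emph{A nonlocal transport equation describing roots of polynomials under differentiation}, Proc. Amer. Math. Soc. 147 (2019).
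\bibitem{VV} B. Valk\'o and B. Vir\'ag, \emph{Continuum limits of random matrices and the Brownian carousel}, Invent. Math. 177 (2009).
\bibitem{Zhu} H. Zhu, \emph{Convergence for small-order derivatives of random polynomials with independent roots}, arXiv:2609.15984.
\end{thebibliography}

\end{document}
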